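\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,algorithm,algorithmic}
\numberwithin{algorithm}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\opt}{\operatorname{opt}}

\title{Weighted Semi-Matching in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the weighted \emph{semi-matching} problem, known in scheduling as $R||\sum C_j$, on a bipartite graph with $n$ vertices and $m$ edges.

For arbitrary nonnegative real weights, we give a randomized algorithm that finds an optimal semi-matching in $m^{1+o(1)}$ time with high probability. It only adds, subtracts and compares weights, and its running time does not depend on them. This improves the $O(nm\log n)$ bound of Fakcharoenphol, Laekhanukit and Nanongkai [ICALP 2010] and is optimal up to the factor $m^{o(1)}$. For integer weights up to $W$, a short reduction gives expected time $m\log^{O(1)}(nW)$.

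The first algorithm extends to min-cost flow with real costs and polynomially bounded integer capacities. In particular, it solves the real-weighted \emph{assignment problem} in $m^{1+o(1)}$ time, improving the $O(nm+n^2\log n)$ bound of Fredman and Tarjan [JACM 1987].
\end{abstract}

\section{Introduction}

This paper is about scheduling jobs on unrelated machines so as to minimize the total completion time. In the language of graphs, this is the \emph{weighted semi-matching} problem.

The input is a bipartite graph $G=(U\cup V,E)$ with $n$ vertices, $m$ edges and no isolated vertex. An edge $uv$ has a real weight $w_{uv}\ge0$, the time that machine $v$ needs for job $u$. A \emph{semi-matching} selects exactly one edge at each job. A machine that receives the weights $w_1\ge\dots\ge w_r$ runs its shortest jobs first, so its total completion time is
\[ w_1+2w_2+\dots+rw_r. \]
We look for a semi-matching that minimizes the sum of this cost over the machines.

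\paragraph{Related works}
Horn~\cite{Horn} and Bruno, Coffman and Sethi~\cite{BCS} solved the problem in $O(n^3)$ time by a reduction to the assignment problem. Fakcharoenphol, Laekhanukit and Nanongkai~\cite{FLN} obtained $O(nm\log n)$ time, and $O(\sqrt n\,m\log n)$ time for unit weights.

Min-cost flow with small integer data has since been solved in almost-linear time~\cite{CKL,BCK23,BCK24}, and very recently in near-linear time~\cite{NL}. This settles the unweighted case, which is a flow problem with $O(m)$ arcs~\cite{HLLT}. The reduction for the weighted case can have $\Theta(n^2)$ edges even when $G$ is sparse~\cite[Appendix B]{FLN}. It therefore gives $n^2\log^{O(1)}(nW)$ time for integer weights up to $W$.

For real weights, we know of no improvement on~\cite{FLN}. There is a reason for this. Adding a large constant to all weights shows that semi-matching contains the assignment problem, where the best bound we know for real weights is $O(nm+n^2\log n)$~\cite{FT}. The corresponding barrier for shortest paths with negative real weights was broken by Fineman~\cite{Fin}, and Hair, Li, Li and Zhang~\cite{HLLZ} have reached $m^{1+o(1)}$ time for that problem.

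\subsection*{Our results and techniques}
We count one unit of time for adding, subtracting or comparing real numbers. All other arithmetic is on numbers with polylogarithmically many bits.

\begin{itemize}
\item \textbf{Real weights:} (Section~\ref{sec:real}) We find an optimal semi-matching in $m^{1+o(1)}$ time with high probability. The weights may span about $m$ different scales, so we cannot afford to scan the graph on each scale. We show that on an average scale only $m^{o(1)}$ arcs need to carry any cost. We then handle all scales with a single energy function, of initial value $O(m\log m)$, that is never reset.
\item \textbf{Integer weights:} (Section~\ref{sec:int}) We reduce the problem to $O(\log(nW))$ min-cost flow problems with $O(m\log n)$ arcs each.
\item \textbf{Assignment and min-cost flow:} (Section~\ref{sec:ext}) The $m^{1+o(1)}$ bound holds for these problems with real costs, provided that the capacities are polynomially bounded integers.
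\end{itemize}

The closest earlier work is the dual interior point method of van den Brand et al.~\cite{BCK24}, which builds on~\cite{CKL}. We use their dynamic tree cut sparsifier, their idea of improving a dual solution one cut at a time, and their observation that the dual tolerates cost increases. Fixing arcs of large reduced cost goes back to Tardos~\cite{Tar}. Our energy is the log-partition function behind the entropic barrier of Bubeck and Eldan~\cite{BE}. Appendix~\ref{sec:forest} adapts tree constructions of R\"acke~\cite{Rac} and M\k{a}dry~\cite{Mad}.

For real weights, we do not obtain a deterministic algorithm, and we do not reduce $m^{o(1)}$ to a polylogarithmic factor.

\section{Real weights}\label{sec:real}

In this section, we prove our main result.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given any nonnegative real weights, runs in $m^{1+o(1)}$ time and returns an optimal semi-matching with high probability.
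\end{theorem}

\subsection*{Overview}

\paragraph{Reduction}
Call a function on an interval with integer ends \emph{quadratic} if it is linear between consecutive integers and its successive slopes increase by a constant $a\ge0$, its \emph{curvature}. It is specified by its first slope and its curvature. In the \emph{quadratic flow problem} we are given a network with at most $m$ arcs and integer demands $b$. Each arc $e$ has an interval $I_e\subseteq[0,Q]$ with integer ends, and a real quadratic cost $f_e$ on $I_e$. We want an integer flow $x$ with net inflows $b$ and $x_e\in I_e$ that minimizes $\sum_e f_e(x_e)$.

\begin{theorem}\label{thm:flow}
If $Q\le m^{O(1)}$, then the quadratic flow problem can be solved in $m^{1+o(1)}$ time with high probability.
\end{theorem}

This implies Theorem~\ref{thm:main}. For a machine $v$ whose edges have weights $w_1\ge\dots\ge w_r$, put $w_{r+1}=0$ and create a path $v_1,\dots,v_{r+1}$ that ends in a common sink. Give the arc $v_jv_{j+1}$ the interval $[0,|U|]$ and the cost $(w_j-w_{j+1})\binom{x+1}{2}$ at integers $x$. Join the job of the $j$th edge to $v_j$ by an arc of capacity $1$ and cost $0$. Each job supplies one unit to the sink.

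The network has $2m$ arcs, and its integer flows are the semi-matchings. Let $x_j$ be the flow on $v_jv_{j+1}$, with $x_0=0$. The path of $v$ costs
\[ \sum_j w_j\left[\tbinom{x_j+1}{2}-\tbinom{x_{j-1}+1}{2}\right]=\sum_{j\text{ selected}}x_jw_j. \]
This is the cost of the machine, because a selected edge $j$ has rank $x_j$ among the selected edges. The rest of the section proves Theorem~\ref{thm:flow}.

\paragraph{Tools}
We use the following results.
\begin{itemize}
\item[(T1)] \cite[Section 1]{BCK24} For a graph with polynomially bounded capacities that undergoes $m$ edge insertions and deletions, a deterministic algorithm explicitly maintains a capacitated tree $T$, containing all vertices of the graph, in total time $m^{1+o(1)}$. For all disjoint vertex sets $A,A'$ of the graph, the minimum $A$--$A'$ cut in $T$ is between $1$ and $\gamma$ times that in the graph, where $\gamma=2^{O(\log^{5/6}m\log\log m)}$.
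\item[(T2)] An integer min-cost flow on $s\le m^{O(1)}$ arcs, with integer data bounded by $m^{O(1)}$, can be found in $s^{1+o(1)}\log^{O(1)}m$ time~\cite{BCK23}. Optimal integer potentials follow in the same expected time, by shortest paths in the residual graph~\cite{BNW}.
\item[(T3)] Connectivity and minimum spanning forests can be maintained deterministically in polylogarithmic amortized time per update~\cite{HLT}. We also use Euler tour trees and top trees~\cite{AHLT}.
\end{itemize}

\paragraph{Conventions}
We assume that the instance is feasible and connected, that $m$ is large, and that $m$ and $Q$ are powers of two. For a \emph{potential} $y$ on the nodes, let $\nabla_ey$ be its value at the head of $e$ minus its value at the tail. To \emph{shift} the functions $f_e$ by $y$ is to replace each $f_e(x)$ by $f_e(x)-x\nabla_ey$. This changes the cost of all feasible flows equally.

For the analysis, fix an optimal integer flow $x^*$. By duality there is a potential $y^*$ such that each $x_e^*$ minimizes $f_e(x)-x\nabla_ey^*$ on $I_e$. The algorithm shrinks the intervals while keeping $x_e^*\in I_e$. An arc is \emph{live} until its interval is a point, and then it is \emph{fixed}. Sums over arcs range over live arcs unless stated otherwise. We abort any run that performs $m^2$ operations.

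Let $k=2^{\lceil\log^{0.9}m\rceil}$, and let $L=O(\log^{0.1}m)$ be the least integer with $k^L>m$. We use the polynomial parameters
\[ \Sigma=m^4,\qquad \Lambda=m^6,\qquad \zeta=\frac1{m^3Q^2},\qquad P=\frac{4\Lambda}{\zeta},\qquad R=4m. \]
We also use $K=(2\gamma)^L\log m=m^{o(1)}$ and the following numbers, rounded down to powers of two:
\[ \epsilon=\frac1{\gamma K\log m},\qquad \kappa=\frac\epsilon\gamma,\qquad \nu=\frac\kappa{\log m},\qquad \delta=\frac\nu{\log^2m}. \]
Constants in $O(\cdot)$ depend only on the exponent in $Q\le m^{O(1)}$.

\paragraph{Our approach}
Each live arc carries a quadratic function $h_e$, initially zero. Up to a shift and small rounding errors, $h_e=\lambda f_e$ for a growing multiplier $\lambda$. An arc is fixed once $h_e$ has a very sharp minimum. We increase $\lambda$ in \emph{phases}, each by at least a polynomial factor.

Sections~\ref{sec:energy}--\ref{sec:analysis} show that a phase takes amortized time $t\,m^{o(1)}$ if, after a shift, the costs are negligible on all but $t$ arcs. This part uses only short numbers. Section~\ref{sec:rounds} finds shifts for which the values $t$ sum to $m^{1+o(1)}$. It is the only part that touches the real costs.

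\subsection{Properties of the energy}\label{sec:energy}

Let $h$ be a continuous convex function on a compact interval $I$ of positive length, and let $x^*\in I$. Put $\hat h=1+h-\min h$. The \emph{width} $\omega(h)$ is the length of $\{x:\hat h(x)\le2\}$. Let $\E_h$ denote expectation under the density proportional to $e^{-h}$ on $I$. For a continuous function $\phi$ on $I$, define
\begin{gather*}
\mu(h)=\E_hx,\qquad \psi(h)=\ln\int_Ie^{h(x^*)-h(x)}dx,\qquad \|\phi\|_h=\inf_{C\in\mathbb R}\sup_{x\in I}\frac{|\phi(x)-C|}{\hat h(x)},\\
\dev_h\phi=\E_h|\phi-\E_h\phi|,\qquad J_h(\phi)=\ln\E_he^{\phi-\E_h\phi}\ge0.
\end{gather*}

\begin{lemma}\label{lem:basic}
Write $\omega=\omega(h)$.
\begin{itemize}
\item[(1)] We have $\omega/4\le\|x\|_h\le\omega$, $\dev_hx=\Omega(\omega)$ and $\dev_h\phi=O(\|\phi\|_h)$.
\item[(2)] We have $\psi(h)\ge\hat h(x^*)-2+\ln\omega$.
\item[(3)] Suppose that $h+\phi$ is convex and $r=\|\phi\|_h\le1/8$. Then $\widehat{h+\phi}=(1\pm2r)\hat h$, $\mu(h+\phi)=\mu(h)\pm O(r\omega)$, and
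\[ \psi(h+\phi)=\psi(h)+\phi(x^*)-\E_h\phi\pm O(r^2). \]
\item[(4)] For every $\phi$, we have $\psi(h-\phi)=\psi(h)+\E_h\phi-\phi(x^*)+J_h(\phi)$ and $\dev_h\phi\le2J_h(\phi)+2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $x_0$ minimize $h$. By convexity, for $s\ge1$ the set $\{\hat h\le1+s\}$ lies in the $s$-fold dilation of $\{\hat h\le2\}$ about $x_0$. So it has length at most $s\omega$, and $|x-x_0|\le\omega\hat h(x)$ for all $x$. The two ends of $\{\hat h\le2\}$ show that $\|x\|_h\ge\omega/4$. Integrating over this set gives (2), and shows that the density is at most $e^{2-\hat h}/\omega$. Hence $\dev_hx=\Omega(\omega)$ and $\E_he^{\hat h/2}=O(1)$. The latter gives the last claim of (1).

The identity in (4) is the definition of $\psi$ rewritten. Put $Y=\phi-\E_h\phi$. Then $\dev_h\phi=2\E_hY^+$, and $e^{\E_hY^+}\le1+\E_he^Y\le2\E_he^Y$. This proves (4).

For (3), add constants so that $h=\hat h$ and $|\phi|\le r\hat h$. Then $h+\phi=(1\pm r)\hat h$ has minimum $1\pm r$, which gives the first claim. Also $|Y|\le r\hat h+O(r)$. Taylor's formula and $\E_he^{\hat h/2}=O(1)$ give $\E_he^{-Y}=1+O(r^2)$ and $\E_h[(x-\mu(h))(e^{-Y}-1)]=O(r\omega)$. The other two claims follow.
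\end{proof}

Under the hypothesis of (3), norms change by a factor $1\pm O(r)$, so the width changes by at most a constant factor. For an arc $e$ we apply these notions to $h_e$ and $x_e^*$, and write $\omega_e$ and $\mu_e$. We omit the subscript $h_e$ when it is clear. The \emph{energy} is
\[ \Phi=\sum_e\bigl(\psi(h_e)+\ln(m\Sigma)\bigr). \]
Initially $\Phi=O(m\log m)$. All widths will stay $\Omega(1/\Sigma)$. By (2), the term of $e$ is then at least $\hat h_e(x_e^*)$, and in particular positive.

\subsection{Data structure}\label{sec:ds}

For each live arc we store a \emph{snapshot} $\bar h_e$, which is an old copy of $h_e$. With it we store a power of two $\bar\omega_e\in[\omega(\bar h_e),4\omega(\bar h_e)]$ and a number $\bar\mu_e$ within $\nu\bar\omega_e$ of $\mu(\bar h_e)$. The snapshot is \emph{accurate} if $\|h_e-\bar h_e\|_{\bar h_e}\le\nu$. In that case $\bar\omega_e=\Theta(\omega_e)$ and $|\bar\mu_e-\mu_e|=O(\nu\omega_e)$. For a fixed arc, $\bar\mu_e$ is its flow.

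Give each live arc the capacity $\bar\omega_e$. Give each fixed arc the capacity $\omega_0=m^{-C}$, for a large constant $C$. We run (T1) on this undirected graph, restarting after every $m$ updates. After doubling $\gamma$, we may assume that the capacities $u(c)$ of the tree edges $c$ are powers of two between $\omega_0$ and $m^{O(1)}$.

Let $X_c$ be the set of network nodes on one side of $c$. By (T1), the arcs crossing $X_c$ have total capacity at most $u(c)$. For a set $X$ of nodes, put
\[ \bar g(X)=\sum_{\text{all }e}\bar\mu_e\nabla_e1_X-b(X),\qquad g(X)=\sum_e(\mu_e-x_e^*)\nabla_e1_X. \]
With accurate snapshots, these differ by at most $O(\nu)$ times the capacity of the live arcs crossing $X$. A tree edge $c$ is \emph{overloaded} if $|\bar g(X_c)|>\kappa u(c)$.

The following operations take $m^{o(1)}$ amortized time, plus $m^{o(1)}$ for each arc listed.

\begin{itemize}
\item \textbf{Shifting.} Each node stores the accumulated shift $\pi$ and at most $L$ auxiliary potentials $y_i$. We can read these values, add a constant to one of them on a set $X_c$, reset one $y_i$ to zero, or add a multiple of $\sum_iy_i$ to $\pi$. These are affine maps, and we apply them lazily in an Euler tour tree of $T$. The function $h_e$ is recovered from $\nabla_e\pi$ and the costs added to $e$ so far.

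\item \textbf{Refreshing an arc.} Read $h_e$ and make it the snapshot. We get $\bar\omega_e$ by binary search. We get $\bar\mu_e$ by Riemann sums with $\nu^{-O(1)}$ points within distance $O(\omega_e\log m)$ of the minimizer.

\item \textbf{Finding an overloaded edge.} The numbers $\bar g(X_c)$ form a flow on $T$. A change of $\bar\mu_e$ changes this flow along a path. When edges leave $T$, we route the imbalances at their ends along paths of the new tree. A top tree supports these path additions and maintains the maximum of $|\bar g(X_c)|-\kappa u(c)$.

\item \textbf{{\sc Sample}$(c,r)$.} Draw $\xi$ uniformly from $(0,1]$ and list the arcs of capacity at least $\xi/r$ that cross $X_c$. An arc of capacity $\bar\omega_e$ that crosses $X_c$ is listed with probability $\min(1,r\bar\omega_e)$. The expected number listed is at most $ru(c)$. To implement this, keep a minimum spanning forest of the union of $T$ and the network, preferring the edges of $T$ and then the arcs of larger capacity. Delete $c$, and keep deleting the replacement edge while its capacity is large enough. Then restore all deleted edges.
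\end{itemize}

We need one more operation. For a vector $z$ on the live arcs, write $\|z\|_1=\sum_e\bar\omega_e|z_e|$ and $\opt(z)=\min_y\|z-\nabla y\|_1$.

\begin{lemma}\label{lem:solve}
Let $v$ be supported on a set $S$ of live arcs, with entries that are multiples of $\zeta$ bounded by $m^3Q\Lambda\Sigma$. Temporarily lower the capacities on $S$ to $\omega_0$. In expected time $(|S|+1)m^{o(1)}$ we can find $y=\sum_c\alpha_c1_{X_c}$, with $O(|S|)$ nonzero coefficients that are multiples of $\zeta$, such that
\[ \beta:=1+\sum_{e\in S}\bar\omega_e|v_e-\nabla_ey|+\sum_c|\alpha_c|u(c) \]
satisfies $\|v-\nabla y\|_1\le\beta\le\gamma\opt(v)+2$.
\end{lemma}

\begin{proof}
We minimize $\beta$ over all functions $y$ on the vertices of $T$, where $\alpha_c$ is the jump of $y$ across $c$. Only the subtree spanned by the ends of the arcs in $S$ matters. Between consecutive ends or branching vertices of this subtree, only the edge of least capacity matters. Dynamic trees extract these $O(|S|)$ edges. What remains is the dual of a min-cost circulation problem on $O(|S|)$ arcs, which (T2) solves.

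The first inequality holds because $u(c)$ bounds the capacity of the cut $X_c$. For the second, let $y'$ attain $\opt(v)$. We may shorten every gap between consecutive values of $y'$ to at most $\|v\|_\infty$, so its range is at most $m\|v\|_\infty$. By (T1), each level set of $y'$ extends to a cut of $T$ with at most $\gamma$ times its capacity. Choose the inclusion-minimal minimum cuts. They are nested by submodularity, so they are the level sets of an extension of $y'$ to $T$. This extension has $\sum_c|\alpha_c|u(c)\le\gamma\sum_{e\notin S}\bar\omega_e|\nabla_ey'|+1$, where the last term covers the arcs of capacity $\omega_0$.
\end{proof}

\subsection{Using the data structure in a phase}\label{sec:phase}

The input of a phase is a quadratic function $q_e$ for each live arc. These functions vanish outside a set $S_0$ of $t\ge1$ arcs. Their slopes are multiples of $\zeta$ bounded by $2\Lambda$. We require that there is a potential $y^q$, unknown to the algorithm, such that
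\begin{equation}\label{eq:s}
s_e(x):=q_e(x)-q_e(x_e^*)-(x-x_e^*)\nabla_ey^q+m^{-3}\ \ge\ 0\qquad\text{for all live $e$ and $x\in I_e$.}
\end{equation}
The phase adds $q_e$ to $h_e$, up to a shift. The variable $\tau$ is the fraction added so far. Let $d=\lfloor\log_kt\rfloor<L$.

\begin{algorithm}[ht]
\caption{{\sc Phase}$(S_0,q)$}
\begin{algorithmic}[1]
\STATE Set $\tau=1/(m^2\Lambda Q)$ and add $\tau q_e$ to $h_e$ for each $e\in S_0$.
\WHILE{$\tau<1$}
\STATE Begin a \emph{stage}: set $\tau'=\tau+\delta2^{\lfloor\log\tau\rfloor}$ and $j=0$, and refresh the live arcs of $S_0$.
\WHILE{$\tau<\tau'$}
\STATE\label{line:fix} Fix each live arc with $\bar\omega_e<1/\Sigma$ at the minimizer of $\bar h_e$.
\IF{some tree edge $c$ is overloaded}
\STATE Make a \emph{cut step} on $c$.
\ELSE
\STATE For $i=0,\dots,d$: if $k^{d-i}$ divides $j$, \emph{build level $i$}.
\STATE Make a \emph{cost step} and increase $j$ by one.
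\ENDIF
\ENDWHILE
\ENDWHILE
\STATE \emph{Trim} and refresh each live arc of $S_0$.
\end{algorithmic}
\end{algorithm}

\paragraph{Cut step}
Let $\alpha=\pm\delta/u(c)$ have the sign of $\bar g(X_c)$. Add $\alpha x\nabla_e1_{X_c}$ to every $h_e$. Then refresh the live arcs listed by {\sc Sample}$(c,1/u(c))$.

\paragraph{Building a level}
For $e\in S_0$, let $p_e$ be the slope of $q_e$ on the unit interval where the slope of $\bar h_e$ is least in absolute value. For other arcs, $p_e=0$. Level $i$ holds a potential $y_i$ and a number $\beta_i$. Put
\[ z_0=p,\qquad z_{i+1}=z_i-\nabla y_i,\qquad B_i=\beta_0+\dots+\beta_i,\qquad B_{-1}=0. \]
For $i\ge1$, let $S_i$ be the set of live arcs refreshed since the latest build of level $i-1$ began.

To build level $i$, let $v_i$ be the restriction of $z_i$ to $S_i$. First \emph{solve} the level: apply Lemma~\ref{lem:solve} to $v_i$ to get $y_i$ and $\beta_i$. Put $r=k^{d-i}/\beta_i$. Call {\sc Sample}$(c,r|\alpha_c|)$ for each term of $y_i$, and list each $e\in S_i$ with probability $\min(1,r\bar\omega_e|(v_i-\nabla y_i)_e|)$. Finally, restore the capacities and refresh the live arcs listed. Their expected number is at most $k^{d-i}$.

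\paragraph{Cost step}
Let $\eta$ be the largest power of two that is at most $\delta/B_d$, or $\tau'-\tau$ if that is smaller. Add $\eta(q_e(x)-x\nabla_e\sum_iy_i)$ to every $h_e$, and add $\eta$ to $\tau$.

\paragraph{Trimming}
Remove from $I_e$ the unit intervals on which the slope of $h_e$ exceeds $\Sigma$ in absolute value. If none remains, fix $e$ at the minimizer of $h_e$.

\medskip
If a step adds $\phi_e$ to $h_e$, we call $\|\phi_e\|_{h_e}$ its \emph{movement} on $e$. We follow the run up to the first moment at which a snapshot is inaccurate or some $x_e^*$ leaves $I_e$. Lemmas~\ref{lem:accurate} and~\ref{lem:steps} show that such a moment is unlikely to occur. A cut step has total movement $O(\delta)$. The next lemma treats cost steps.

\begin{lemma}\label{lem:direction}
\begin{itemize}
\item[(1)] During a stage, $\|q_e-p_ex\|_{\bar h_e}\le4/\tau$ for each live $e\in S_0$.
\item[(2)] When level $i$ is solved, $\|z_{i+1}\|_1\le B_i\le(2\gamma)^{i+1}(\opt^*+2)$. Here $\opt^*$ is the largest value of $\opt(p)$ at a build of the current stage.
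\item[(3)] A cost step has movement $O(\delta)$ on each arc, and total movement $O(\eta(B_d+t/\tau))$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Let $a$ and $A$ be the curvatures of $q_e$ and $\bar h_e$. The snapshot was taken in this stage, so $A\ge\tau a/2$. Move $j$ unit intervals away from the one that defines $p_e$. There $q_e-p_ex$ has absolute slope $ja$. The absolute slope of $\bar h_e$ there is at least $jA/2$, by the choice of the defining interval. Now integrate from a minimizer of $\bar h_e$.

(2) Let $z'=z_i-v_i$. We claim that $\|z'\|_1\le B_{i-1}$. For $i=0$ we have $z'=0$. For $i\ge1$, neither $z_i$ nor $\bar\omega$ has changed outside $S_i$ since level $i-1$ was solved, so the claim follows by induction. Hence $\|z_{i+1}\|_1\le B_{i-1}+\beta_i$. Since $z_i$ differs from $p$ by a gradient,
\[ \beta_i\le\gamma\opt(v_i)+2\le\gamma(\opt(p)+B_{i-1})+2. \]
The bound on $B_i$ follows by induction.

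We also check the hypothesis of Lemma~\ref{lem:solve}. Since $\opt(p)=O(mQ\Lambda)$, we have $B_i\le m^2Q\Lambda$. So the entries of $z_{i+1}$ are $O(\Sigma B_i)$ when level $i$ is solved. Later they change only with $p$, by at most $4\Lambda$.

(3) Level $d$ is built before every cost step. The step adds $\eta(q_e-p_ex)+\eta(z_{d+1})_ex$ to $h_e$, where $p$ and $z_{d+1}$ are taken at the moment level $d$ was solved. Apply (1) and (2), and use $\eta\le\delta\tau$ and $\eta\le\delta/B_d$.
\end{proof}

\begin{lemma}\label{lem:accurate}
With probability $1-o(1)$, no snapshot becomes inaccurate.
\end{lemma}

\begin{proof}
Consider an arc $e$ from one refresh until the next. Call each random chance of listing $e$ a \emph{trial}. Every trial uses fresh randomness, and its success probability is determined by the past. Let $\sigma$ be the sum of the success probabilities of the trials so far. Then $\exp(\sigma)$ times the indicator that all trials failed is a supermartingale. So with probability at least $1-m^{-5}$, the failed trials have $\sigma\le5\ln m$. We take a union bound over all refreshes.

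It remains to show that $\|h_e-\bar h_e\|_{\bar h_e}=O(\delta(\sigma+1))$, which is less than $\nu$. The first step and the last step contribute $O(\delta)$, and so does line~1. The terms $\eta(q_e-p_ex)$ also contribute $O(\delta)$, since $S_0$ is refreshed in every stage. A cut step with a failed trial contributes at most $\delta$ times the probability of that trial.

Consider any other cost step. Let $l\le d$ be the first level whose current build began after the refresh. At that build, either $e\in S_l$, or $l=0$ and $p_e=0$. At the current builds of the levels $i>l$, we had $e\notin S_i$. Therefore
\[ (z_{d+1})_e=\sum_{i=l}^d(v_i-\nabla y_i)_e. \]
A build of level $i$ serves at most $k^{d-i}$ cost steps, each with $\eta\le\delta/\beta_i$. Its total contribution is thus at most $\delta r\bar\omega_e|(v_i-\nabla y_i)_e|$, where $r=k^{d-i}/\beta_i$. This is at most $\delta$ times the sum of the probabilities of the trials of that build, all of which failed.
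\end{proof}

\subsection{Bounding the number of steps}\label{sec:analysis}

Call the functions $h_e$ \emph{centered} if the latest search found no overloaded edge and no step has been made since. They are centered at every build and just before every cost step. Put $\Gamma=\sum_e\E s_e\ge0$. The following inequality is used twice, once for a single step and once for the whole change since the phase began.

\begin{lemma}\label{lem:center}
Suppose that the functions $h_e$ are centered. Let $\phi_e=\theta q_e-x\nabla_ey$ for some $\theta\ge0$ and some potential $y$. Then
\[ \sum_e\bigl(\E\phi_e-\phi_e(x_e^*)\bigr)\ \ge\ \theta\Gamma/2-\theta-O(\epsilon)\sum_e\dev\phi_e. \]
\end{lemma}

\begin{proof}
Let $X$ be a set of nodes. Summing the tree flow over a minimum cut of $T$ between $X$ and the other nodes shows that $|\bar g(X)|$ is at most $\kappa\gamma$ times the capacity of the cut $X$. If no live arc crosses $X$, then $g(X)=0$. Otherwise the fixed arcs contribute negligibly to this capacity. In both cases $|g(X)|=O(\epsilon)\sum_e\omega_e|\nabla_e1_X|$. Integrating over level sets gives, for every potential $y'$,
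\[ \Bigl|\sum_e(\mu_e-x_e^*)\nabla_ey'\Bigr|=O(\epsilon)\sum_e\omega_e|\nabla_ey'|. \]
Take $y'=\theta y^q-y$. By~\eqref{eq:s},
\[ \phi_e(x)-\phi_e(x_e^*)=\theta(s_e(x)-m^{-3})+(x-x_e^*)\nabla_ey'. \]
Since $s_e\ge0$, we have $\dev s_e\le2\E s_e$. Lemma~\ref{lem:basic}(1) then gives $\omega_e|\nabla_ey'|=O(\dev\phi_e+\theta\E s_e)$. Take expectations in the last display and sum over $e$.
\end{proof}

\begin{lemma}\label{lem:steps}
A cut step lowers $\Phi$ by $\Omega(\kappa\delta)$. A cost step raises $\Phi$ by at most $\eta+O(\epsilon\eta(B_d+t/\tau))$. All widths stay $\Omega(1/\Sigma)$. Fixing and trimming keep $x_e^*\in I_e$ and do not raise $\Phi$.
\end{lemma}

\begin{proof}
In a cut step, $\alpha g(X_c)\ge\delta(\kappa-O(\nu))$. By Lemma~\ref{lem:basic}(3), $\Phi$ changes by $-\alpha g(X_c)+O(\delta^2)$. For a cost step, combine Lemma~\ref{lem:basic}(3), Lemma~\ref{lem:center} with $\theta=\eta$, and Lemma~\ref{lem:direction}(3).

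Line~\ref{line:fix} is executed before each step, and a step changes widths by at most a constant factor. Line~1 changes the differences of each $h_e$ by only $O(m^{-2})$. A trimmed live arc has width at least $1/\Sigma$. So all widths are $\Omega(1/\Sigma)$.

There are at most $m^2$ steps, so $\Phi=O(m^3)$. Hence $\hat h_e(x_e^*)=O(m^3)$ for every live arc. On the other hand, every integer excluded by line~\ref{line:fix} or by trimming has $\hat h_e\ge\Sigma/2$. So $x_e^*$ is not excluded. Fixing removes a positive term of $\Phi$, and trimming decreases an integral.
\end{proof}

\begin{lemma}\label{lem:gamma}
At a centered moment, let $\Delta'$ be the decrease of $\Phi$ since the phase began, and let $M$ be the total movement since then. Then
\[ \tau\Gamma\le2\Delta'+O(1+\epsilon M)\qquad\text{and}\qquad\opt(p)=O(\Gamma+t/\tau). \]
\end{lemma}

\begin{proof}
Let $\phi_e$ be the change of $h_e$ since the phase began. It has the form in Lemma~\ref{lem:center} with $\theta=\tau$. The arcs fixed in the meantime had positive terms in $\Phi$. So Lemmas~\ref{lem:basic}(4) and~\ref{lem:center} give
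\[ \Delta'\ge\sum_e\bigl(\psi(h_e-\phi_e)-\psi(h_e)\bigr)\ge\tau\Gamma/2-1+\sum_e\bigl(J(\phi_e)-O(\epsilon)\dev\phi_e\bigr). \]
Let $M_e$ be the total movement on $e$, including line~1. We claim that $\dev\phi_e\le2J(\phi_e)+O(M_e)$. If $M_e\ge1$, this is Lemma~\ref{lem:basic}(4). If $M_e<1$, then by Lemma~\ref{lem:basic}(3) all norms that $e$ had during the phase agree up to a constant factor, and so $\|\phi_e\|_{h_e}=O(M_e)$. The claim gives the first bound, since $J\ge0$.

For the second bound, $(p_e-\nabla_ey^q)x$ equals $s_e-(q_e-p_ex)$ up to a constant. Take $\dev$, sum over $e$, and use Lemmas~\ref{lem:basic}(1) and~\ref{lem:direction}(1).
\end{proof}

\begin{proposition}\label{prop:phases}
A sequence of phases of sizes $t_1,t_2,\dots$ takes expected time $m^{o(1)}(m+\sum_jt_j)$, up to the first inaccurate snapshot.
\end{proposition}

\begin{proof}
Consider one phase, or the part of it that is executed. Let $\Delta$ be the decrease of $\Phi$ over it, which may be negative. Let $n_c$ be the number of cut steps, and let $Z$ be the sum of $\eta(B_d+t/\tau)$ over the cost steps.

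By Lemma~\ref{lem:steps}, there is a constant $C_0\ge2$ such that all increases of $\Phi$ sum to at most $Y/2$, where $Y=C_0(\epsilon Z+1)$. Put $F=\Delta+Y\ge Y/2$. All decreases of $\Phi$ sum to at most $F$. So $\kappa\delta n_c=O(F)$, and $\Delta'\le F$ at every moment. The total movement is $M=O(Z+\delta n_c+1)$, so $\epsilon M=O(\gamma F)$.

Lemma~\ref{lem:gamma} now gives $\opt(p)=O((\gamma F+t)/\tau)$ at every build. Within a stage, $\tau$ changes by at most a factor of two. Over the phase, $\sum\eta/\tau=O(\log m)$. By Lemma~\ref{lem:direction}(2),
\[ Z=O(K(\gamma F+t)). \]
Since $\epsilon\gamma K\le1/\log m$, we get $Y\le C_0+F/2+t$, and hence
\[ F\le2\Delta+2t+2C_0. \]
There are $O(\delta^{-1}\log m)$ stages, and all but one cost step of each stage has $\eta B_d\ge\delta/2$. So the phase makes $m^{o(1)}(F+t)$ steps. The values $\Delta$ of all phases sum to at most the initial energy $O(m\log m)$. The total number of steps is therefore $m^{o(1)}(m+\sum_jt_j)$.

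It remains to pay for refreshes and builds. A cut step causes $O(1)$ refreshes in expectation. Consider a stage with $j$ cost steps. It builds level $i$ at most $j/k^{d-i}+1$ times, so its builds cause at most $L(j+t)$ refreshes in expectation. Since $t<k^{d+1}$, the sets $S_0$ of its level-$0$ builds have total size at most $jk+t$. For $i\ge1$, a refresh puts an arc into $S_i$ for at most $k$ builds of level $i$. All these costs are within the bound.
\end{proof}

\subsection{Choosing the arcs of a phase}\label{sec:rounds}

We maintain \emph{reduced costs} $\tilde f_e$, which are a shift of the costs $f_e$. The \emph{size} of a live arc is the largest absolute slope of $\tilde f_e$ on $I_e$. We also maintain sets of live arcs
\[ A_0\supseteq A_1\supseteq\dots\supseteq A_L=\emptyset,\qquad |A_i|\le m_i:=m/k^i, \]
where $A_0$ contains all live arcs. A \emph{cluster} of level $i$ is a connected component of the graph of live arcs outside $A_i$. Let $H_i$ be the multigraph with the clusters as vertices and $A_i$ as edges.

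To \emph{flatten} along a spanning forest of $H_i$ is to shift the reduced costs so that every arc of the forest has first slope zero, using a potential that is constant on each cluster. This changes only the arcs of $A_i$. We keep a connectivity structure (T3) for the clusters of each level. So $H_i$ can be constructed and flattened in time $m_i\log^{O(1)}m$.

We choose the forests with the following lemma, proved in Appendix~\ref{sec:forest}. Here $\gamma_0=(\log m)^{O(L)}$.

\begin{lemma}\label{lem:forest}
Let $H$ be a multigraph with at most $M\le m$ edges, where $M$ is a power of two. In time $M\,m^{o(1)}$ we can sample a spanning forest $F$ with the following property. For every edge set $D$, the expected number of edges of $H$ whose ends are disconnected in $F\setminus D$ is at most $\gamma_0|D|+M/(8k)$.
\end{lemma}

The procedure {\sc Select}$(i)$ samples $O(\log m)$ such forests of $H_i$, with $M=m_i$. For each forest it tries flattening and sets aside the $\lfloor m_{i+1}\rfloor$ arcs of $A_i$ of largest size. Let $\vartheta$ be the largest size among the remaining arcs of $A_i$, or zero if there are none. It keeps the forest with the smallest $\vartheta$, and the arcs set aside become $A_{i+1}$.

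\begin{lemma}\label{lem:select}
With probability $1-m^{-3}$ the following holds. If some shift, constant on the clusters of level $i$, gives size at most $\sigma$ to all but $m_{i+1}/(8\gamma_0)$ arcs of $A_i$, then $\vartheta\le2m\sigma$.
\end{lemma}

\begin{proof}
Take the least such $\sigma$, and let $D$ be its set of exceptions. These do not depend on the sampled forests. By Lemma~\ref{lem:forest} and Markov's inequality, each forest $F$ has probability at least $1/2$ that at most $m_{i+1}/2$ arcs have their ends disconnected in $F\setminus D$.

Consider any other arc $e\notin D$ after flattening along $F$. If $e\in F$, its slopes differ by at most $2\sigma$ and the first is zero. Otherwise $e$ closes a cycle with $F\setminus D$. A signed sum of slopes around a cycle is invariant under shifts, so $e$ has size at most $m\sigma$. Thus at most $m_{i+1}$ arcs have size above $2m\sigma$.
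\end{proof}

From now on we assume that the conclusion holds in every call. The main algorithm proceeds in \emph{rounds}. Each round has an \emph{index} $i$ and computes a \emph{scale} $\theta$.

\begin{algorithm}[ht]
\caption{One round}
\begin{algorithmic}[1]
\STATE In the first round, let $i=0$. Otherwise, let $i$ be the largest index such that all live arcs outside $A_i$ have size at most $\theta/(RP)$, where $\theta$ is the previous scale.
\STATE Flatten along any spanning forest of $H_i$. Let the new scale $\theta$ be the least number such that all sizes in $A_i$ are at most $\theta$ and all other sizes are at most $\theta/P$.
\STATE If $\theta=0$, return any feasible integer flow within the current intervals.
\STATE If $A_i\ne\emptyset$, run {\sc Phase} with $S_0=A_i$. For $e\in A_i$, get $q_e$ from $\Lambda\tilde f_e/\theta$ by rounding its first slope and its curvature down to multiples of $\zeta$. (On a unit interval the curvature is taken to be $0$.)
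\STATE Call {\sc Select}$(l)$ for $l=i,\dots,L-1$.
\end{algorithmic}
\end{algorithm}

The rounding in line~4 is a long division with $O(\log m)$ bits, so it needs only additions, subtractions and comparisons of reals. For every live arc, including those with $q_e=0$, the slopes of $q_e$ and $\Lambda\tilde f_e/\theta$ differ by at most $Q\zeta$. Suppose that $\tilde f$ is $f$ shifted by $\tilde y$. Then~\eqref{eq:s} holds with $y^q=\Lambda(y^*-\tilde y)/\theta$, because $Q^2\zeta=m^{-3}$.

\begin{lemma}\label{lem:scale}
The scale at least halves from each round to the next. After a round of scale $\theta$, some shift makes all sizes at most $\theta/R$. Trimming changes each interval $O(\log m)$ times in total.
\end{lemma}

\begin{proof}
We use induction on the rounds. Let $\theta$ be the previous scale, and consider the state after line~2. A forest arc has size at most $2\theta/R$, which bounds the differences of its slopes. Any other arc of $A_i$ closes a cycle with forest arcs and live arcs outside $A_i$. By the induction hypothesis, a signed sum of slopes around this cycle is at most $m\theta/R$ in absolute value. So the arc has size at most $m\theta/R+m\theta/(RP)\le\theta/2$. The arcs outside $A_i$ have size at most $\theta/(RP)$. Thus the scale halves.

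Now let $\theta$ be the new scale. If $A_i=\emptyset$, all sizes are at most $\theta/P\le\theta/R$. Otherwise a phase is run. Suppose that $h_e$ is not linear on $I_e$ during this phase. Then some phase so far gave $e$ positive curvature, so the curvature $a_e$ of $f_e$ is at least $\zeta\theta/\Lambda=4\theta/P$. The size of $e$ is at least $a_e/2$. Hence $e\in A_i$ and $4\theta/P\le a_e\le2\theta$. This can hold in only $O(\log m)$ rounds. Trimming an arc with linear $h_e$ either fixes it or does nothing, so the last claim follows.

After the phase, all slopes of all $h_e$ are $O(\Sigma)$. For $e\in A_i$ this is due to trimming. For the other arcs, $h_e$ is linear and has width $\Omega(1/\Sigma)$. Let $\lambda\ge\Lambda/\theta$ be the sum of the multipliers of all phases so far. Up to a shift, the slopes of $h_e$ are those of $\lambda f_e$, with an error of at most $m^2Q\zeta\le1$. So some shift makes all sizes $O(\Sigma\theta/\Lambda)$, which is less than $\theta/R$.
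\end{proof}

An \emph{epoch} of level $i$ is the period between two consecutive choices of the set $A_i$. Level $0$ has a single epoch.

\begin{lemma}\label{lem:epoch}
For $i<L$, an epoch of level $i$ contains $O(k\gamma_0\log^2m)$ rounds of index $i$.
\end{lemma}

\begin{proof}
During the epoch, $A_i$ only loses arcs and the clusters of level $i$ only split. Mark the ends of the arcs that are in $A_i$ when the epoch begins. When a cluster splits in two, call the part with more marked ends its \emph{heir}, breaking ties arbitrarily. We say that the ends in the other part \emph{move}. An \emph{event} is a move, or a change of the interval of an arc of $A_i$. Each end moves $O(\log m)$ times, so by Lemma~\ref{lem:scale} the epoch has $O(m_i\log m)$ events.

Let $r_1<r_2<\cdots$ be its rounds of index $i$, and put $\ell=\lceil\log(2mRP)\rceil$. We claim that more than $m_{i+1}/(8\gamma_0)$ events occur between the call {\sc Select}$(i)$ in round $r_a$ and line~2 of round $r_{a+\ell}$. This claim implies the lemma.

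Let $\vartheta$ be the value from that call, and let $\theta'$ be the scale of the round just before $r_{a+1}$. Until round $r_{a+1}$, no size in $A_i\setminus A_{i+1}$ increases. As that round has index $i$, we get
\[ \vartheta>\theta'/(RP). \]
After line~2 of round $r_{a+\ell}$, all sizes are at most $\sigma=\theta'/(2mRP)$. Let $y$ be the total shift from the start of the call to that moment. It is constant on the clusters of level $i$ at that moment. Give each cluster that existed at the call the value of $y$ on its last heir. This defines a shift for the graph $H_i$ of the call, under which every arc of $A_i$ without an event has size at most $\sigma$. If the claim failed, Lemma~\ref{lem:select} would give $\vartheta\le2m\sigma=\theta'/(RP)$, a contradiction.
\end{proof}

\subsection{Running time}

Only rounds of index less than $i$ start new epochs of level $i$. By Lemma~\ref{lem:epoch} and induction, the number of rounds of index $i<L$ is $O(k\gamma_0\log^2m)^{i+1}$. The sum of $m_i$ over all these rounds is therefore at most
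\[ L\,m\,k\cdot O(\gamma_0\log^2m)^L=m\,k\,(\log m)^{O(L^2)}=m^{1+o(1)}. \]
A round of index $L$ changes no size and sets $\theta$ to $P$ times the largest size. So two such rounds are never consecutive.

We keep the sizes of each set $A_i\setminus A_{i+1}$ in a heap. Apart from its phase, a round of index $i$ then takes amortized time $(m_i+1)m^{o(1)}$. By Proposition~\ref{prop:phases}, all phases together take expected time $m^{1+o(1)}$.

When $\theta=0$, every reduced cost is constant on its interval. All feasible flows within the current intervals then have the same cost, and $x^*$ is one of them. So the flow returned, which we find by (T2), is optimal.

The conclusions of Lemmas~\ref{lem:accurate} and~\ref{lem:select} hold throughout with probability $1-o(1)$. By Markov's inequality, a run with a suitable time limit of $m^{1+o(1)}$ returns an optimal flow with probability at least $1/2$. We make $O(\log m)$ runs and keep the cheapest feasible flow. This proves Theorems~\ref{thm:flow} and~\ref{thm:main}.

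\section{Integer weights}\label{sec:int}

For integer weights, the network of Section~\ref{sec:real} can be handled by a few calls to a linear min-cost flow algorithm. The method is piecewise-linear approximation, in the tradition of Hochbaum and Shanthikumar~\cite{HS}. We use two flow algorithms. For $s$ arcs and integer data bounded by $N\ge s$, the algorithm of~\cite[Theorem 2.1]{NL} takes expected time $s\log^{O(1)}N$. The deterministic algorithm of~\cite[Theorem 1.1]{BCK23} takes time $s^{1+o(1)}\log U_0\log C_0$, where $U_0$ bounds the capacities and demands and $C_0$ bounds the costs.

\begin{theorem}
For integer weights in $[0,W]$ with $W\ge2$, an optimal semi-matching can be found in expected time $m\log^{O(1)}(nW)$, and deterministically in time $m^{1+o(1)}\log^2(nW)$.
\end{theorem}

\begin{proof}
Let $x$ be a feasible integer flow. Let $f'_e$ interpolate $f_e$ linearly between the ends of $I_e$, the point $x_e$, and the points $x_e\pm2^j$ that lie in $I_e$. Then $f'_e$ is convex and $f'_e\ge f_e$. It has $O(\log n)$ pieces with half-integer slopes. So one min-cost flow computation on $O(m\log n)$ arcs gives an integer flow $x'$ that minimizes $\sum_ef'_e$, even among fractional flows.

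If $x_e^*\ne x_e$, there is an interpolation point between $(x_e+x_e^*)/2$ and $x_e^*$. By convexity,
\[ f'_e\bigl((x_e+x_e^*)/2\bigr)\le\bigl(f_e(x_e)+f_e(x_e^*)\bigr)/2. \]
This also holds if $x_e^*=x_e$. So replacing $x$ by $x'$ at least halves the gap to the optimum. The gap is an integer that starts at $n^2W$ or less, so $O(\log(nW))$ iterations suffice.
\end{proof}

\section{Extension to assignment and min-cost flow}\label{sec:ext}

Linear costs are quadratic with curvature zero, so Theorem~\ref{thm:flow} has the following consequence.

\begin{corollary}
Min-cost flow on $m$ arcs, with arbitrary real costs and integer capacities bounded by $m^{O(1)}$, can be solved in $m^{1+o(1)}$ time with high probability. In particular, so can minimum-weight perfect matching in a bipartite graph with $m$ edges and real weights.
\end{corollary}

The answers can also be certified. A flow is optimal exactly when its residual graph, with the marginal costs as lengths, has a feasible potential. We can search for one by running the Las Vegas shortest path algorithm of~\cite{HLLZ} with a time limit, and start again if none is found. This makes our algorithms Las Vegas, with expected time $m^{1+o(1)}$ in the model of~\cite{HLLZ}.

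\appendix
\section*{APPENDIX}

\section{Sampling a forest}\label{sec:forest}

In this section, we prove Lemma~\ref{lem:forest}. We pad $H$ with loops so that it has exactly $M$ edges. We make it connected by identifying one vertex from each component, which does not change its cycles.

For a spanning tree $T$, let $\mathrm{load}_T(e)$ be the number of edges of $H$ whose path in $T$ uses $e$. Given positive lengths $\ell_e$, one can find in near-linear time a spanning tree with
\begin{equation}\label{eq:lsst}
\sum_{e\in T}\ell_e\,\mathrm{load}_T(e)\le\alpha\sum_{e\in H}\ell_e,\qquad\alpha=O(\log m\log\log m).
\end{equation}
This is the weighted low-stretch tree theorem of~\cite{AN}, as stated in~\cite[Section 2]{BCK23}, with the weights equal to the lengths.

\paragraph{From a tree to a rooted forest}
Put $r=2k^4$, and let the \emph{volume} of a vertex set be the sum of its degrees in $H$. Root $T$ anywhere and mark the root. Going from the leaves upwards, mark a vertex when it and the unmarked vertices still attached below it have volume more than $r$. Then close the marked set under lowest common ancestors. Each component of unmarked vertices now has volume at most $r$ and at most two marked neighbors. If $M\le k^4$, only the root is marked. Otherwise $O(M/k^4)$ vertices are marked.

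On the path from each marked vertex to its nearest marked proper ancestor, remove an edge of least load. Every tree of the resulting forest $F$ has exactly one marked vertex, its \emph{root}. For $e\in F$, let $X_e$ be the set of vertices that $e$ separates from their root, and let $\partial X_e$ be the set of edges of $H$ leaving it. The set $X_e$ is connected and unmarked. The edges of $T$ that leave it are $e$ and at most one removed edge, whose load is at most that of $e$. Hence
\[ |\partial X_e|\le\min\{r,\ 2\,\mathrm{load}_T(e)\}. \]
For $e\notin F$ we put $\partial X_e=\emptyset$.

\paragraph{Spreading the load}
Start with unit lengths and repeat the following $r$ times. Find a tree satisfying~\eqref{eq:lsst}, form its forest, and multiply each $\ell_e$ by $1+|\partial X_e|/r$. Each iteration multiplies the total length by at most $1+2\alpha/r$, so all lengths stay below $M\exp(2\alpha)$. Since $1+s\ge2^s$ for $s\in[0,1]$, the average of $|\partial X_e|$ over the iterations is at most $\log(M\exp(2\alpha))$, for every $e$.

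Let $F$ be one of the $r$ forests, chosen uniformly, and put
\[ D'=D\cup\bigcup_{e\in D}\partial X_e. \]
Then $\E|D'|\le\gamma_1|D|$ with $\gamma_1=O(\log^2m)$. Consider an edge outside $D'$. Its two ends lie below exactly the same edges of $D\cap F$. So in $F\setminus D$, either both ends are connected to their roots, or they are connected to each other. If $M\le k^4$, there is only one root, and we return $F$.

\paragraph{Recursion}
If $M>k^4$, contract $F$ to get a graph $H'$ with $n'=O(M/k^4)$ vertices. Sample $M/k$ of its $M$ edges uniformly and independently. Recursively compute a forest $F'$ of the sample, and return $F\cup F'$ extended to a spanning forest. The depth of the recursion is at most $L$, and the total time is $M\,m^{o(1)}$.

Suppose that an edge is outside $D'$ and that, in $H'$, its ends are equal or connected by $F'\setminus D'$. By the previous paragraph, its ends in $H$ are then connected by $(F\cup F')\setminus D$. So apart from $D'$, we need only count the edges of $H'$ that are cut by the partition into components of $F'\setminus D'$.

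Fix a partition of the vertices of $H'$ that cuts a fraction $\sigma>k^{-2}$ of its edges. By the Chernoff bound, it cuts less than a fraction $\sigma/2$ of the sample with probability at most $\exp(-M/(8k^3))$. There are only $\exp(O(Mk^{-4}\log m))$ partitions. So with probability at least $1-k^{-2}$, every partition cuts a fraction of $H'$ that is at most $k^{-2}$ plus twice the fraction it cuts in the sample.

Suppose that at depth $j$ the expected fraction of disconnected edges is at most $a_j|D|/M+b_j$, for every $D$. The expected fraction of the sample that lies in $D'$ is at most $\gamma_1|D|/M$. We can therefore take $a_0=\gamma_1$, $b_0=0$ and
\[ a_{j+1}=\gamma_1+2\gamma_1a_j,\qquad b_{j+1}=2b_j+2k^{-2}. \]
Thus $a_L\le(3\gamma_1)^{L+1}=:\gamma_0$ and $b_L\le2^{L+1}k^{-2}\le1/(8k)$. This proves Lemma~\ref{lem:forest}.

\end{document}
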